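\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\LR}{L(\mathbb R)}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\HOD}{\mathrm{HOD}}

\begin{document}
\title[A weakly compact $\aleph_1$ with no Kurepa trees]
{On the consistency strength of a weakly compact $\aleph_1$\\
with no Kurepa trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show in ZF+DC that if $\aleph_1\to(\aleph_1)^2_2$ and there are no
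Kurepa trees, then the Axiom of Determinacy holds in $\LR$. The tree
property on $\aleph_2$ can replace the hypothesis on Kurepa trees.
Thus in $\LR$ determinacy is equivalent to a statement about colorings
of pairs and trees on $\aleph_1$. Also, over ZF+DC, the weak compactness
of $\aleph_1$ and $\aleph_2$ together is equiconsistent with infinitely
many Woodin cardinals. The main step is an absoluteness theorem for the
core model below $\aleph_1$.
\end{abstract}
\maketitle

\section{Introduction}

Aronszajn's tree and Sierpi\'nski's coloring show that K\"onig's lemma
and Ramsey's theorem both fail at $\aleph_1$. Both examples depend on the
axiom of choice. Leshem \cite{Le} showed that the absence of Aronszajn
trees definable over $H_{\omega_1}$ has exactly the strength of a
$\Pi^1_1$ reflecting cardinal. From a weakly compact cardinal, the method
of Jech \cite{Je} gives a model of ZF+DC in which $\aleph_1$ is itself
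weakly compact, that is, $\aleph_1\to(\aleph_1)^2_2$.

The opposite pathology, a tree with too many branches, is also cheap to
remove. Silver \cite{Si} obtained a model with no Kurepa trees from an
inaccessible cardinal. Jech's model does contain a Kurepa tree, namely the
full binary tree of the ground model.

The tree property on two consecutive cardinals is much stronger. In ZFC
there is a wide gap between Abraham's upper bound \cite{Ab} and the lower
bounds which began with Foreman, Magidor and Schindler \cite{FMS}. In ZF,
Schindler \cite{Sch} obtained an inner model with a Woodin cardinal from
two consecutive weakly compact cardinals and a suitably large ordinal
above them. Busche and Schindler \cite{BS} reached infinitely many Woodin
cardinals from a hypothesis on all uncountable cardinals. Trang and
Wilson \cite{TW} proved in ZF+DC that the failure of $\square_{\omega_1}$
gives AD in $\LR$, provided that there is a countably complete fine
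measure on $P_{\omega_1}(\mathbb R)$. They asked what remains without such
a measure \cite[Question 7.2]{TW}.

In the other direction, Solovay showed that under AD both $\aleph_1$ and
$\aleph_2$ are measurable, and every subset of $\omega_1$ is constructible
from a real (see \cite[\S28]{Ka}). Kechris and Woodin \cite{KW} found a
combinatorial equivalent of AD in $\LR$: the existence of strong partition
cardinals cofinal in $\Theta$.

We shall see that it is enough to look at $\aleph_1$, and at colorings of
pairs.

\begin{theorem}\label{main}
Assume {\rm ZF+DC} and $\aleph_1\to(\aleph_1)^2_2$. Assume also that
\begin{itemize}
\item[(A)] there are no Kurepa trees, or
\item[(B)] $\aleph_2$ has the tree property.
\end{itemize}
Then $\LR\models{\rm AD}$.
\end{theorem}

The proof is a core model induction. At a typical step one has an operator
$F$ on countable sets, and wants to contradict the existence of the core
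model $K$ built relative to $F$. Schindler's argument uses the fact that
$K$ is the same in $\HOD$ and in its Vop\v enka extensions. For this $F$
must be defined on sets as large as the Vop\v enka algebra, and in $\LR$
not even the sharp operator reaches that far. Trang and Wilson use their
fine measure at this point.

We show instead that $K$ does not change below $\omega_1$. In Steel's
inductive definition \cite{St96}, a mouse is kept out of $K$ by a
counterexample, which is itself a mouse of a certain kind. We prove that the
possible counterexamples are exactly the countable hulls of a well-ordered
family of direct limits. They therefore form a Suslin set, and
counterexamples reflect to small generic extensions of $\HOD$. The use of
direct limits of mice comes from the analysis of $\HOD^{\LR}$
\cite{St95}. The argument that the family is well-ordered is modeled on
\cite{MaSt} and \cite{St93}. A different way of stabilizing $K$, in ZFC,
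appears in \cite{GSS}.

Section \ref{trees} fixes the definitions and builds the ultrapowers that
we need. Section \ref{core} collects the quoted results on scales and on
the core model. In section \ref{order} we rank and compare Steel's
$\alpha$-strong mice, and in section \ref{absolute} we prove the
absoluteness theorem. Section \ref{lower} completes the proof of theorem
\ref{main} and derives the equivalences. Section \ref{remarks} lists what
remains open.

\section{Trees on $\aleph_1$ without choice}\label{trees}

We work in ZF+DC. Throughout, $\kappa$ is $\omega_1^V$, which is regular.

\begin{definition}
A \emph{$\lambda$-tree} is a well-orderable tree of height $\lambda$ whose
levels have size less than $\lambda$. The \emph{tree property} on $\lambda$
says that every $\lambda$-tree has a cofinal branch. A \emph{Kurepa tree}
is a $\kappa$-tree whose set of cofinal branches cannot be injected into
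$\kappa$.
\end{definition}

\begin{lemma}\label{ult}
Assume $\kappa\to(\kappa)^2_2$, and let $H$ be an inner model of {\rm ZFC}.
\begin{itemize}
\item[(a)] $\kappa$ is inaccessible in $H$.
\item[(b)] Suppose that in $H$, $N\prec H_{\kappa^+}$ is transitive, has size
$\kappa$, and contains $V_\kappa$ as an element. Then there is an
ultrafilter $U$ on $P(\kappa)\cap N$ such that any countably many members
of $U$ have unbounded intersection.
\end{itemize}
\end{lemma}

\begin{proof}
Sierpi\'nski's coloring shows that there is no $\kappa$-sequence of
distinct reals. This gives (a).

The usual proof that $\lambda\to(\lambda)^2_2$ implies the tree property
on $\lambda$ needs no choice. For (b) we use the tree of \cite[\S5]{Le}.
Let $\langle A_\iota:\iota<\kappa\rangle\in H$ enumerate $P(\kappa)\cap N$,
and write $A^0=A$ and $A^1=\kappa\setminus A$. The functions $s:\xi\to2$ in
$H$, for $\xi<\kappa$, such that $\bigcap_{\iota<\xi}A_\iota^{s(\iota)}$ is
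unbounded form a $\kappa$-tree, by (a). A cofinal branch determines $U$.
\end{proof}

We call the resulting map $j:N\to N^*={\rm Ult}(N,U)$ a \emph{small
ultrapower}. It is elementary with critical point $\kappa$, and $N^*$ is
transitive of size $\kappa$. Any countable elementary substructure of $N^*$
has an elementary embedding into $N$ which inverts $j$ where both are
defined. If $a\in N$ is transitive, then $a$ has size at most $\kappa$ in
$N$, so $a$ and $j\rest a$ belong to $N^*$.

\section{The core model}\label{core}

From now until the end of the proof of theorem \ref{main} we assume its
hypotheses, and we suppose that AD fails in $\LR$.

A \emph{self-justifying system} is a countable family of sets of reals,
closed under complements, each member of which has a scale whose norm
relations are in the family.

\begin{fact}[Kechris--Woodin \cite{KW}, Steel \cite{St83}]\label{sjs}
There is a self-justifying system $\A$ which contains an undetermined set.
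\end{fact}

Here is how this follows from those papers. Let $\beta$ be least such that
$J_{\beta+1}(\mathbb R)$ contains an undetermined set. Then $\beta$ ends a
$\Sigma_1$-gap. By the transfer theorem of \cite{KW}, either the gap is
weak, or it is $[\beta,\beta]$ and $J_\beta(\mathbb R)$ is inadmissible. In
both cases \cite{St83} gives a boldface pointclass $\Gamma_0$, closed under
$\exists^{\mathbb R}$ and with the scale property, such that the sets of
reals in $J_{\beta+1}(\mathbb R)$ are those in the classes
$\Gamma_{n+1}=\exists^{\mathbb R}\forall^{\mathbb R}\Gamma_n$. Let $n$ be
least such that $\Gamma_n\cap\check\Gamma_n$ contains an undetermined set.
By the second periodicity theorem $\Gamma_n$ has the scale property. So
$\Gamma_n\cap\check\Gamma_n$ is closed under scales, and DC gives $\A$.

Fix $\A$, and a set of ordinals $T$ coding the trees of the scales on its
members. For $B\subseteq\kappa$ let $H_B=\HOD_{T,B}$.

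\begin{definition}
A \emph{universe} is a model $H_B[g]$, where $g\in V$ is generic over $H_B$
for a forcing in $V_\kappa^{H_B}$.
\end{definition}

By lemma \ref{ult}(a), such generics exist, and $V_\kappa^H$ consists of
hereditarily countable sets for every universe $H$. Any two universes are
contained in a third. Any countably many hereditarily countable sets are
hereditarily countable in a single universe.

Let $F$ be the term relation operator of $\A$; see \cite{Wi}, and
\cite{CMI}, \cite{ST} for mice built relative to an operator. It adjoins to
a countable set $X$ the relations
\[
\text{``for comeager many $g:\omega\to X$ extending $p$, }\ \dot x^g\in A\text{''}
\qquad (A\in\A),
\]
for simple names $\dot x$ of reals. The members of $\A$ and their Borel
preimages have the Baire property, by lemma \ref{ult}(a). The operator $F$
has condensation, relativizes well, and determines itself on generic
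extensions. So $F\rest V^H_\kappa\in H$ for every universe $H$.
\emph{From now on premouse means $F$-premouse, and we quote the results of
core model theory in their $F$-relativized form.}

Each of the displayed relations, and its negation, is witnessed by a
strategy in an unfolded Banach--Mazur game on one of the trees coded by
$T$. Consequently
\begin{equation}\label{suslin}
\parbox{0.82\textwidth}{the set of codes of countable premice and its
complement are projections of trees in $H_\emptyset$.}
\end{equation}

The next lemma is the only place where (A) or (B) is used. For a premouse
$W$ of height $\kappa$, possibly over a countable well-ordered base, let
\[
D(W)=\bigcup\{P(\kappa)\cap j(W) : j:N\to N^*\text{ is a small
ultrapower with } W\in N\}.
\]

\begin{lemma}\label{few}
If $W$ satisfies the condensation theorem \cite[\S8]{MiSt} for its own
levels, then $|D(W)|\le\kappa$.
\end{lemma}

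\begin{proof}
The members of $D(W)$ give distinct cofinal branches of the $\kappa$-tree
$2^{<\kappa}\cap W$. So the lemma holds under (A).

Assume (B). Let $\N_0$ and $\N_1$ be levels of $j_0(W)$ and $j_1(W)$ which
project to $\kappa$. We follow the argument of \cite{JSSS} to see that they
are lined up. Collapse a countable elementary substructure of a large
$V_\theta$ containing both, and let $\bar\kappa$ be its intersection with
$\kappa$. Then $\bar\kappa$ is a cardinal of $W$, and the image of $\N_k$ is
the collapse of the hull of $\bar\kappa$ and the standard parameter in
$\N_k$. By condensation in $j_k(W)$ it is a level of $W$. So by
elementarity one of $\N_0,\N_1$ is an initial segment of the other.

Let $S$ be the union of all such levels. Then $D(W)\subseteq S$, and the
height of $S$ is at most $\omega_2$. If it were $\omega_2$, then $\omega_2$
would be the successor of the inaccessible $\kappa$ in $L[S]$. By Specker's
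theorem $L[S]$ would contain a special $\omega_2$-tree, contradicting (B).
\end{proof}

\begin{lemma}\label{sharp}
$F^\sharp(X)$ exists for every countable well-ordered transitive $X$.
\end{lemma}

\begin{proof}
This is Kunen's argument. Let $W=L^F_\kappa(X)$. By lemma \ref{few} there is
a small ultrapower $j:N\to N^*$ such that $N$ contains $W$ and an
enumeration of $D(W)$. Then
$\{A\in P(\kappa)\cap j(W):\kappa\in j(A)\}$ is a normal, weakly amenable
$j(W)$-ultrafilter, and it is countably complete. So the countable iterates
of a countable hull of $j(W)|(\kappa^+)^{j(W)}$ by the collapse of this
ultrafilter embed back into $j(W)$, and from there into levels of $W$. They
are therefore premice.
\end{proof}

The sharps are definable and lift to small generic extensions, so
$V_\kappa^H$ is closed under $F^\sharp$ in every universe $H$. This is enough
for the theory of \cite{St96}; compare \cite{ScSt}, \cite{Sch} and
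\cite{TW}. One works in $L^F(V_\eta^H)$, with a well-ordering of $V_\eta^H$
adjoined, for large $\eta<\kappa$, and lets $\Omega$ be an indiscernible.

The $K^c$ of this model neither reaches $M_1^{F,\sharp}$ nor has a Woodin
cardinal. Otherwise Neeman's theorem \cite{Ne}, applied in $H$ to the term
relations, would give a winning strategy in $H$ for each $A\in\A$. Since $H$
has trees for $A$ and its complement, the strategy would win in $V$. Hence
the core model $K=K^H$, of height $\kappa$, exists in every universe $H$.

We recall its inductive definition. Let $\alpha$ be an infinite cardinal of
$K$. There are a weasel $W$ and an elementary $e:W\to K^c$ such that $\Omega$
is thick in $W$, $\alpha$ is a cardinal of $W$, $W|\alpha=K|\alpha$, and
\begin{equation}\label{def}
K|\alpha\subseteq{\rm Hull}^W(\Gamma)\quad\text{for every thick }\Gamma.
\end{equation}
We say that a map \emph{fixes $\alpha$} if it is the identity on the
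ordinals below $\alpha$.

\begin{definition}
An \emph{$\alpha$-model} is a passive premouse $\M\rhd K|\alpha$ of height
less than $\kappa$ and below $M_1^{F,\sharp}$, which satisfies ${\rm ZFC}^-$ and
``$\alpha$ is a cardinal, there is a largest cardinal, and there is no Woodin
cardinal''. It is \emph{$\alpha$-strong} if it has an elementary embedding,
fixing $\alpha$, into an initial segment of the last model of an iteration
tree on $W$ all of whose extenders satisfy $\nu(E)\ge\alpha$.
\end{definition}

Let $\cP$ and $\M$ be $\alpha$-models. Trees on the phalanx
$(\cP,\M,\alpha)$ are normal, use only extenders of length above $\alpha$,
and apply those with critical point below $\alpha$ to $\cP$. For a tree $\U$
of limit length, $\Q(\U)$ is the first level of $L^F(\M(\U))$ which defines
a failure of $\delta(\U)$ to be Woodin or projects below $\delta(\U)$, if
there is one. At most one cofinal branch has a model with $\Q(\U)$ as an
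initial segment. A putative tree is \emph{guided} if it chooses such a branch
at every limit stage. It is \emph{bad} if it is guided and either
\begin{itemize}
\item it has a last model which is not a well-founded premouse, or
\item it has limit length, $\Q(\U)$ exists, and there is no such branch.
\end{itemize}
By (\ref{suslin}) and Shoenfield's theorem, the codes of countable bad trees
form the projection of a tree in $H_\emptyset$. Badness is absolute between
$V$ and the universes.

\begin{fact}\label{K}
The following hold in every universe.
\begin{itemize}
\item[(K1)] $K$ satisfies condensation and has no Woodin cardinals. Both $K$
and the property of being $\alpha$-strong are independent of
$\eta,\Omega,W$, are definable over $(V_\kappa,F)$, and are unchanged by
forcing in $V_\kappa$.
\item[(K2)] The proper levels of $K|(\alpha^+)^K$ are exactly the proper
levels of $\M|(\alpha^+)^\M$, for $\alpha$-strong $\M$. (If $\alpha$ is the
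largest cardinal of $\M$, read $\M$ for $\M|(\alpha^+)^\M$.)
\item[(K3)] An $\alpha$-model $\M$ fails to be $\alpha$-strong iff there is a
bad tree on some $(\cP,\M,\alpha)$, where $\cP$ is an $\alpha$-model which is
$\beta$-strong for all infinite $K$-cardinals $\beta<\alpha$. In that case
$\cP$ can be taken $\alpha$-strong, and $\cP$ and the tree can be taken
countable if $\M$ is.
\item[(K4)] Let $\xi<\nu$ be inaccessible. Let $N_0\models{\rm ZFC}^-$ be
transitive and countably closed, with $V_\xi\in N_0$ and
$P(\xi)\cap K\subseteq N_0$. Let $G$ be a $(\xi,\nu)$-extender over $N_0$ such
that $V_\nu\subseteq{\rm Ult}(N_0,G)$ and $i_G(K|\xi)|\nu=K|\nu$. Then
$(G\rest\nu')\cap K\in K$ for all $\nu'<\nu$.
\end{itemize}
\end{fact}

For (K1)--(K3) see \cite[\S\S5--6]{St96}, in particular theorems 6.11 and
6.14. The bad tree in (K3) comes from the failed comparison of
$(W,\M,\alpha)$ with $W$, and the $W$ side supplies its $\Q$-structures.
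(K4) is the maximality theorem \cite[Theorem 2.3]{ScSt}, applied by induction
on $\nu'$ as in the proof of \cite[Theorem 3.1]{ScSt}.

\section{Ordering the $\alpha$-strong mice}\label{order}

In this section we work inside one universe, in which the $K$-cardinal
$\alpha$ is countable. Countable means countable there. Fix $W$ and $e$ as
above, and let $\gamma=\sup e[\alpha]$.

\begin{definition}\label{moves}
Let $\cP,\M$ be countable and $\alpha$-strong. Let $\U$ be a countable guided
tree on $(\cP,\M,\alpha)$, possibly trivial, with last model $\N$.
\begin{itemize}
\item If $\N$ lies above $\M$ and the branch does not drop, the branch
embedding $\M\to\N$ is a \emph{simple stretch}. A \emph{stretch} is a finite
composition of simple stretches. We also call its target a stretch of $\M$.
\item An $\alpha$-model $\Q\unlhd\N$ is a \emph{descendant} of $\M$ if
$\Q\ne\N$, or the branch drops, or $\N$ lies above $\cP$.
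\end{itemize}
\end{definition}

Stretches fix $\alpha$. We need a Dodd--Jensen lemma for these notions. The
usual one does not apply, since a descendant lying above $\cP$ can be far
above $\M$ in the mouse order. We use the realizations from Steel's
iterability proof instead.

Following \cite[\S9]{St96}, a \emph{realization} of a countable premouse
$\N\rhd K|\alpha$ is a triple $(\R,\xi,\pi)$ such that:
\begin{itemize}
\item $\R=(R,\in,\delta)$ is a countably closed coarse premouse with
$V_\gamma\subseteq V_\delta^\R$, and $\xi<\delta$;
\item the $\xi$th level of the $K^c$ construction of $\R$ agrees with $K^c$
below $\gamma$;
\item $\pi$ embeds $\N$ into the core of this level of the appropriate degree,
and $\pi\rest\alpha=e\rest\alpha$.
\end{itemize}
For an $\alpha$-model, $\pi$ is fully elementary. The realization is
\emph{roomy} if $\R$ has $\delta$ cutoff points, that is, ordinals $\theta$
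for which $(V_\theta^\R,\in,\delta)$ is a coarse premouse. Realizations of
$\cP$ and of $\M$ together form a realization of the phalanx
$(\cP,\M,\alpha)$.

\begin{fact}[Steel {\cite[\S9]{St96}}]\label{real}
Let $\cP,\M$ be countable $\alpha$-models.
\begin{itemize}
\item[(R1)] If $\M$ is $\alpha$-strong, then it has a realization with
$V_\delta^\R\equiv V_\Omega$.
\item[(R2)] If $(\R,\xi,\pi)$ realizes $\N$, $\alpha$ is a cardinal of $\N$,
and $\M\lhd\N$, then $\M$ has a realization $(\R,\xi',\pi')$ with $\xi'<\xi$.
\end{itemize}
Suppose further that $(\R_0,\xi_0,\pi_0)$ and $(\R_1,\xi_1,\pi_1)$ are roomy
realizations of $\cP$ and $\M$. Then there is no countable bad tree on
$(\cP,\M,\alpha)$. Moreover, let $\N$ be the last model of a countable guided
tree on this phalanx.
\begin{itemize}
\item[(R3)] If $\N$ lies above $\M$, then it has a realization
$(\R_1,\xi,\pi)$. If the branch drops then $\xi<\xi_1$. Otherwise $\xi=\xi_1$
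and $\pi\circ i=\pi_1$, where $i$ is the branch embedding.
\item[(R4)] If $\N$ lies above $\cP$, then it has a realization $(\R,\xi,\pi)$
with $\R\in\R_1$ and $V_\delta^\R\equiv V_{\delta_0}^{\R_0}$.
\end{itemize}
\end{fact}

Since not all of this is in the statement of Steel's theorem, we indicate
where it is found. (R2) is resurrection. (R3) and the absence of bad trees
are theorem 9.14 of \cite{St96}. A realizable branch other than the guided
one is excluded by the uniqueness of branches.

(R4) is the break point case of the induction which proves that theorem. That
case says that if a node is a break point at a later node, then a realization
of the tree up to the first node extends to a realization up to the second,
and the coarse premouse at the second node is an element of the one at the
first. Break points are defined from an enumeration of the nodes. We list the
two roots first. Then neither root survives at a later node, so the root $\M$
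is a break point at the last node. The coarse premouse at a node is obtained
from the one at its root by taking cutoffs, Skolem hulls and images under
certificates. This gives the elementary equivalence. (R1) is the same case
for a tree on $W$, followed by (R2), as in the proof of
\cite[Theorem 6.9]{St96}.

\begin{lemma}\label{room}
\begin{itemize}
\item[(a)] If $(\R,\xi,\pi)$ is a realization and $\delta$ is a limit of
inaccessibles of $\R$, then there is a roomy realization $(\R',\xi,\pi)$ with
$\R'\in\R$.
\item[(b)] A countable $\alpha$-model is $\alpha$-strong iff it has a roomy
realization. In that case it has a roomy realization in which $\delta$ is a
limit of inaccessibles.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take inaccessibles $\delta'<\theta$ of $\R$ between $\max(\xi,\gamma)$
and $\delta$, and let $\R'=(V_\theta^\R,\in,\delta')$. Its $K^c$ construction
is an initial segment of that of $\R$, and it has $\theta$ cutoff points.

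(b) Suppose $\M$ is $\alpha$-strong, and apply (a) to the realization given by
(R1). Since $V_\delta^\R\equiv V_\Omega$, we can choose $\delta'$ to be a limit
of inaccessibles. Conversely, suppose $\M$ has a roomy realization but is not
$\alpha$-strong. By (K3) there is a countable bad tree on $(\cP,\M,\alpha)$ for
some countable $\alpha$-strong $\cP$. But $\cP$ has a roomy realization too,
contradicting fact \ref{real}.
\end{proof}

For a countable $\alpha$-strong $\M$ and an ordinal $\zeta\in\M$, let $r(\M)$
and $r(\M,\zeta)$ be the lexicographically least values of
\[
(\R\cap{\rm Ord},\ \xi)\qquad\text{and}\qquad
(\R\cap{\rm Ord},\ \xi,\ \pi(\zeta))
\]
as $(\R,\xi,\pi)$ ranges over the roomy realizations of $\M$. Note that
$r(\M,\zeta)$ is strictly increasing in $\zeta$.

\begin{lemma}\label{rank}
Let $\M$ be countable and $\alpha$-strong.
\begin{itemize}
\item[(a)] If $i:\M\to\N$ is a stretch, then $\N$ is $\alpha$-strong,
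$r(\N)=r(\M)$, and $i$ is the only stretch from $\M$ to $\N$.
\item[(b)] If $\Q$ is a descendant of $\M$, then $\Q$ is $\alpha$-strong and
$r(\Q)<r(\M)$.
\item[(c)] The direct limit of a chain $\M\to\M_1\to\M_2\to\cdots$ of stretches
is well-founded and $\alpha$-strong.
\end{itemize}
\end{lemma}

\begin{proof}
In each application of fact \ref{real} we give $\cP$ a roomy realization in
which $\delta_0$ is a limit of inaccessibles.

(a) By (R3), every roomy realization $(\R,\xi,\pi)$ of $\M$ extends to a
realization $(\R,\xi,\pi')$ of $\N$ with $\pi'\circ i=\pi$. So $\N$ is
$\alpha$-strong by lemma \ref{room}(b). Conversely, composing with $i$ turns a
roomy realization of $\N$ into one of $\M$. Hence $r(\N)=r(\M)$ and
$r(\N,i(\zeta))=r(\M,\zeta)$ for every $\zeta$. The last equation determines
$i$ on the ordinals, and therefore determines $i$.

(b) Let $(\R_1,\xi_1,\pi_1)$ attain $r(\M)$, and let $\N\unrhd\Q$ be the last
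model of the tree. If $\N$ lies above $\M$, then (R3) and (R2) realize $\Q$ in
$\R_1$ at a level below $\xi_1$. If $\N$ lies above $\cP$, then (R4) and (R2)
realize $\Q$ in some $\R\in\R_1$ whose $\delta$ is a limit of inaccessibles.
Lemma \ref{room}(a) then gives a roomy realization of $\Q$ in a coarse premouse
of smaller height than $\R_1$.

(c) Apply (R3) repeatedly. This gives commuting realizations of the $\M_n$
with the same roomy $\R$ and the same $\xi$. Their limit is a roomy
realization of the direct limit.
\end{proof}

\begin{lemma}\label{compare}
Let $\M_0,\M_1$ be countable and $\alpha$-strong. Then some stretch of one of
them is a stretch or a descendant of the other.
\end{lemma}

\begin{proof}
The phalanxes $(W,\M_0,\alpha)$ and $(W,\M_1,\alpha)$ are
$(\Omega+1)$-iterable \cite[Theorem 6.11]{St96}. Coiterate them, and let
$\N_0,\N_1$ be the last models.

We claim that it is not the case that both main branches lie above $W$ and do
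not drop. Otherwise, by the universality of $W$, we have $\N_0=\N_1$ and the
branch embeddings $i_0,i_1$ have a thick class of common fixed points. By
(\ref{def}) they agree on $K|\alpha$. Their critical points are below
$\alpha$. So they have the same critical point $\sigma$, and they agree on
$P(\sigma)\cap W$. Then the first extenders on the two branches are
compatible, which cannot happen in a coiteration.

Next, the coiteration ends before $\Omega$. Suppose not. The usual termination
argument shows that one of the main branches sends no smaller ordinal to
$\Omega$. That branch lies above $W$ and does not drop, so its last model
computes $\lambda^+$ correctly for stationarily many inaccessible
$\lambda<\Omega$. By the claim, the other branch iterates a premouse of size
less than $\Omega$ to height at least $\Omega$. So its last model computes
$\lambda^+$ incorrectly on a club. But the two models agree below $\Omega$.

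By symmetry we may assume that $\N_0\unlhd\N_1$ and that the branch to $\N_0$
does not drop. If $\N_0$ lay above $W$, both last models would have height
$\Omega$, contradicting the claim. So $\N_0$ lies above $\M_0$.

It remains to make the trees countable. Let $\theta<\Omega$ be a successor
cardinal of $W$ above the height of $\N_0$ and the lengths of all extenders
used. Both trees can be read as trees with $W|\theta$ in place of $W$, and
$\N_0$ is still an initial segment of the last model on the other side.
Collapse a countable elementary substructure containing all these objects. The
collapse does not move $\alpha$, $\M_0$ or $\M_1$. It sends $W|\theta$ to a
countable $\alpha$-strong $\cP$, and by condensation it sends the trees to
guided trees on $(\cP,\M_k,\alpha)$. The image of $\N_0$ is a stretch of
$\M_0$, and it is a stretch or a descendant of $\M_1$.
\end{proof}

\section{The absoluteness of the core model}\label{absolute}

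We return to $V$.

\begin{definition}
An ordinal $\alpha<\kappa$ is \emph{absolute} if
\begin{itemize}
\item[(i)] $\alpha$ is an infinite cardinal of $K^H$ for every universe $H$,
and $K^H|\alpha$ does not depend on $H$;
\item[(ii)] each $\alpha$-model is $\alpha$-strong in all or in none of the
universes that contain it.
\end{itemize}
\end{definition}

For absolute $\alpha$ we can speak of $\alpha$-strong models, stretches and
descendants without naming a universe. Any countably many such models and
trees are countable in one universe, and there the lemmas of section
\ref{order} apply to them.

\begin{lemma}\label{limit}
Let $\alpha$ be absolute. There is a well-ordered sequence
$\langle\K^\alpha_\iota\rangle$ of transitive structures, definable uniformly
from $T$ and $\alpha$ and belonging to $H_\emptyset$, with the following
property. An $\alpha$-model is $\alpha$-strong iff it has an elementary
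embedding fixing $\alpha$ into some $\K^\alpha_\iota$.
\end{lemma}

\begin{proof}
Let $\sim$ be the equivalence relation on the $\alpha$-strong models generated
by the stretches. For classes $c$ and $d$, write $c<d$ if some member of $c$ is
a descendant of some member of $d$.

By lemma \ref{compare}, distinct classes are comparable. Suppose that
$c_0>c_1>\cdots$. By DC choose witnesses to these relations, together with
finite chains of stretches connecting the two chosen members of each $c_n$.
Take a universe in which all of this is countable. There lemma \ref{rank}
gives an infinite descending sequence of values of $r$, which is impossible.
So $<$ is a well-ordering of the classes.

Fix a class $c$, and let $\M_0,\M_1\in c$. In a universe where a chain
connecting them is countable we have $r(\M_0)=r(\M_1)$. By lemma \ref{rank},
a stretch of one cannot be a descendant of the other there. So by lemma
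\ref{compare} they have a common stretch. Stretches between two given models
are unique, so they commute. Thus $c$, with all the stretches between its
members, is a directed system. Let $\K_c$ be its direct limit. Every member of
$c$ embeds into $\K_c$ by a map fixing $\alpha$.

By DC, any countable subset of $\K_c$ lies in the image of the direct limit of
an $\omega$-chain from the system. By lemma \ref{rank}(c) this limit is
well-founded and $\alpha$-strong. Hence $\K_c$ is well-founded, and we take it
to be transitive. For the same reason, an $\alpha$-model which embeds into
$\K_c$ fixing $\alpha$ also embeds into an $\alpha$-strong model fixing
$\alpha$. It is therefore $\alpha$-strong.

Let $\K^\alpha_\iota$ be $\K_c$ for the $\iota$th class $c$. The construction
used only $T$ and $\alpha$, and each $\K_c$ has a definable well-ordering. So
the sequence belongs to $H_\emptyset$.
\end{proof}

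\begin{theorem}\label{abs}
Every infinite cardinal of $K^{H_\emptyset}$ is absolute. In particular, all
universes have the same core model.
\end{theorem}

\begin{proof}
Let $\alpha$ be such a cardinal, and assume that the smaller ones are absolute.

Clause (i) is clear if $\alpha=\omega$ or $\alpha$ is a limit cardinal. Suppose
that $\alpha$ is the successor of $\beta$ in $K^{H_\emptyset}$. Let $S^H$ be
$K^H$ up to its own $\beta^+$. Since $\beta$ is absolute, (K2) shows that
$H\subseteq H'$ implies that every proper level of $S^H$ is a level of
$S^{H'}$. The universes are directed, so the $S^H$ are lined up. Hence each of
their proper levels is definable from $T$ and ordinals, and belongs to
$H_\emptyset$. Cofinally many proper levels of $S^H$ are $\beta$-models. These
are $\beta$-strong in $H$, hence in $H_\emptyset$. So (K2) gives
$S^H=S^{H_\emptyset}$, and this proves (i).

For (ii) it is enough to consider universes $H\subseteq H'$ and an
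$\alpha$-model $\M\in H$. Suppose first that $\M$ is not $\alpha$-strong in
$H$. Let $\cP$ and $\U$ witness this as in (K3). By the induction hypothesis
$\cP$ is still $\beta$-strong in $H'$ for all infinite $K$-cardinals
$\beta<\alpha$, and $\U$ is still bad. So $\M$ is not $\alpha$-strong in $H'$.

Now suppose that $\M$ is not $\alpha$-strong in $H'$. Let $g\in V$ be generic
over $H$ for collapsing $\M$ to be countable. Then $H[g]$ is a universe, and it
contains $\langle\K^\beta_\iota\rangle_{\beta<\alpha,\,\iota}$. In $H[g]$ form
the tree of attempts to build the following objects:
\begin{itemize}
\item a code of a countable $\alpha$-model $\cP$ and a code of a bad tree on
$(\cP,\M,\alpha)$, with branches certifying these codes through the trees of
section \ref{core};
\item for each infinite $K$-cardinal $\beta<\alpha$, an index $\iota$ and an
elementary embedding $\cP\to\K^\beta_\iota$ fixing $\beta$.
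\end{itemize}
Since $\alpha$ and $\M$ are countable in $H[g]$, this is a tree of finite
sequences of ordinals. By (K3) in $H'$ and lemma \ref{limit}, it has an
infinite branch in $V$. So it has one in $H[g]$. The model $\cP$ given by this
branch is $\beta$-strong for all the relevant $\beta$, again by lemma
\ref{limit}. By (K3), $\M$ is not $\alpha$-strong in $H[g]$. By (K1), it is not
$\alpha$-strong in $H$.
\end{proof}

\section{The lower bound}\label{lower}

With theorem \ref{abs} in place of generic absoluteness, we can finish as in
\cite{Sch} and \cite{TW}.

\begin{proof}[Proof of theorem \ref{main}]
Let $K$ be the common core model. By lemma \ref{few} there is
$B\subseteq\kappa$ coding an enumeration of $D(K)$. Let $H=H_B$. By theorem
\ref{abs}, $K^H=K$.

In $H$ choose transitive elementary submodels $N_0\in N$ of $H_{\kappa^+}$, of
size $\kappa$ and closed under countable sequences, such that $V_\kappa$,
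$F\rest V_\kappa$ and $B$ belong to $N_0$. Let $j:N\to N^*$ be a small
ultrapower. Then $j(K)$ is the core model of $V_{j(\kappa)}^{N^*}$, and fact
\ref{K} holds there. By the choice of $B$,
\[
P(\kappa)\cap j(K)\subseteq D(K)\subseteq N_0 .
\]
Both $N_0$ and $j\rest N_0$ belong to $N^*$. Also $N_0$ is countably closed in
$N^*$, since $N^*$ contains an enumeration of $N_0$ in type $\kappa$ from $N$,
and has the same countable subsets of $\kappa$ as $H$.

Since $\kappa$ is inaccessible in $N^*$, it is a limit of inaccessibles of $N$.
So the inaccessibles $\nu$ of $N^*$ are cofinal in $j(\kappa)$. For such
$\nu>\kappa$, let $G_\nu\in N^*$ be the $(\kappa,\nu)$-extender derived from
$j\rest N_0$. Since $V_\kappa,K\in N_0$, we have
$V_\nu^{N^*}\subseteq{\rm Ult}(N_0,G_\nu)$ and
$i_{G_\nu}(K)|\nu=j(K)|\nu$. So by (K4) in $N^*$, every proper initial segment
of the $(\kappa,j(\kappa))$-extender over $j(K)$ derived from $j$ belongs to
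$j(K)$.

Let $f:\kappa\to\kappa$ be in $j(K)$. Then $f\in N_0$. Take $\nu$ as above with
$\nu>j(f)(\kappa)$, and let $E=G_\nu\cap j(K)$. Then $E\in j(K)$, the
ultrapower by $E$ contains $j(K)|\nu$, and $i_E(f)(\kappa)<\nu$. Thus $\kappa$
is a Shelah cardinal, hence a Woodin cardinal, of $j(K)$. This contradicts
(K1). So AD holds in $\LR$.
\end{proof}

\begin{coro}[ZF+DC]\label{equiv}
In $\LR$ the following are equivalent:
\begin{itemize}
\item[1.] {\rm AD}.
\item[2.] $\aleph_1\to(\aleph_1)^2_2$ and there are no Kurepa trees.
\item[3.] $\aleph_1\to(\aleph_1)^2_2$ and $\aleph_2\to(\aleph_2)^2_2$.
\item[4.] Every real has a sharp, and every subset of $\omega_1$ is
constructible from a real.
\end{itemize}
\end{coro}

\begin{proof}
DC holds in $\LR$. So $2\Rightarrow1$ and $3\Rightarrow1$ follow from theorem
\ref{main}. The implications $1\Rightarrow3$ and $1\Rightarrow4$ are the
results of Solovay mentioned in the introduction.

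Assume 4. Every coloring lies in some $L[x]$, where $\kappa$ is weakly compact.
So $\kappa\to(\kappa)^2_2$. Let $S\in L[x]$ be a $\kappa$-tree on $\kappa$, and
let $b\in L[x,y]$ be a cofinal branch. There is an elementary
$k:L[x,y]\to L[x,y]$ with critical point $\kappa$. Then $b$ is the set of
predecessors of a node on level $\kappa$ of $k(S)\in L[x]$, so $b\in L[x]$.
Since $x^\sharp$ exists, $P(\kappa)\cap L[x]$ has size $\kappa$. This gives 2.
\end{proof}

By Woodin's theorem on the consistency strength of AD (see \cite[\S32]{Ka}) we
obtain:

\begin{coro}
The following are equiconsistent:
\begin{itemize}
\item[1.] {\rm ZF+DC} $+$ $\aleph_1$ is weakly compact $+$ there are no Kurepa
trees.
\item[2.] {\rm ZF+DC} $+$ $\aleph_1$ and $\aleph_2$ are both weakly compact.
\item[3.] {\rm ZFC} $+$ there are infinitely many Woodin cardinals.
\end{itemize}
\end{coro}

\section{Remarks on weaker hypotheses}\label{remarks}

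The partition relation was used only through two consequences: the tree
property on $\aleph_1$, and the absence of an $\omega_1$-sequence of distinct
reals. We do not know whether the second can be dropped. For the same reason we
have not settled the exact form of \cite[Question 7.2]{TW}, in which $\omega_1$
is only assumed to be threadable. DC is used in an essential way in lemma
\ref{limit}, so the strength of two consecutive weakly compact cardinals in ZF
alone is also left open.

Finally, one may ask whether $\omega_1\to(\omega_1)^{\omega_1}$ can be added to
the list in corollary \ref{equiv}. By theorem \ref{main}, this is the same as
asking whether in $\LR$ it rules out Kurepa trees.

\begin{thebibliography}{99}

\bibitem{Ab} U. Abraham, \emph{Aronszajn trees on $\aleph_2$ and $\aleph_3$},
Ann. Pure Appl. Logic 24 (1983).

\bibitem{BS} D. Busche and R. Schindler, \emph{The strength of choiceless
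patterns of singular and weakly compact cardinals}, Ann. Pure Appl. Logic 159
(2009).

\bibitem{FMS} M. Foreman, M. Magidor and R. Schindler, \emph{The consistency
strength of successive cardinals with the tree property}, J. Symbolic Logic 66
(2001).

\bibitem{GSS} M. Gitik, R. Schindler and S. Shelah, \emph{Pcf theory and Woodin
cardinals}, in Logic Colloquium '02; arXiv:math/0211433.

\bibitem{Je} T. Jech, \emph{$\omega_1$ can be measurable}, Israel J. Math. 6
(1968).

\bibitem{JSSS} R. Jensen, E. Schimmerling, R. Schindler and J. Steel,
\emph{Stacking mice}, J. Symbolic Logic 74 (2009).

\bibitem{Ka} A. Kanamori, \emph{The Higher Infinite}, 2nd ed., Springer, 2003.

\bibitem{KW} A. S. Kechris and W. H. Woodin, \emph{Equivalence of partition
properties and determinacy}, Proc. Nat. Acad. Sci. U.S.A. 80 (1983).

\bibitem{Le} A. Leshem, \emph{On the consistency of the definable tree property
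on $\aleph_1$}, J. Symbolic Logic 65 (2000).

\bibitem{MaSt} D. A. Martin and J. R. Steel, \emph{Iteration trees}, J. Amer.
Math. Soc. 7 (1994).

\bibitem{MiSt} W. J. Mitchell and J. R. Steel, \emph{Fine Structure and
Iteration Trees}, Lecture Notes in Logic 3, Springer, 1994.

\bibitem{Ne} I. Neeman, \emph{Optimal proofs of determinacy}, Bull. Symbolic
Logic 1 (1995).

\bibitem{ScSt} E. Schimmerling and J. R. Steel, \emph{The maximality of the core
model}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem{Sch} R. Schindler, \emph{Successive weakly compact or singular
cardinals}, J. Symbolic Logic 64 (1999).

\bibitem{CMI} R. Schindler and J. R. Steel, \emph{The Core Model Induction},
book manuscript.

\bibitem{ST} F. Schlutzenberg and N. Trang, \emph{The fine structure of operator
mice}, arXiv:1604.00083.

\bibitem{Si} J. Silver, \emph{The independence of Kurepa's conjecture and
two-cardinal conjectures in model theory}, in Axiomatic Set Theory, Proc.
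Sympos. Pure Math. 13, part I, 1971.

\bibitem{St83} J. R. Steel, \emph{Scales in $L(\mathbb R)$}, in Cabal Seminar
79--81, Lecture Notes in Math. 1019, Springer, 1983.

\bibitem{St93} J. R. Steel, \emph{The well-foundedness of the Mitchell order},
J. Symbolic Logic 58 (1993).

\bibitem{St95} J. R. Steel, \emph{$\HOD^{L(\mathbb R)}$ is a core model below
$\Theta$}, Bull. Symbolic Logic 1 (1995).

\bibitem{St96} J. R. Steel, \emph{The Core Model Iterability Problem}, Lecture
Notes in Logic 8, Springer, 1996.

\bibitem{TW} N. Trang and T. Wilson, \emph{Determinacy from strong compactness
of $\omega_1$}, Ann. Pure Appl. Logic 172 (2021); arXiv:1609.05411.

\bibitem{Wi} T. Wilson, \emph{Contributions to Descriptive Inner Model Theory},
Ph.D. thesis, University of California, Berkeley, 2012.

\end{thebibliography}
\end{document}
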